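\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ba}{\mathbf a}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\diag}{\mathrm{diag}}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title[Central derivatives near the boundary of the eigencurve]{Central derivatives of $L$-functions near the boundary of the eigencurve}
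\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Near the boundary of weight space the eigencurve breaks up into infinitely many $p$-adic families, those of slope zero being the Hida families. We prove that in $100\%$ of these families the self-dual twist of \emph{every} classical weight two member has analytic rank zero or one, as dictated by its root number. In each of the remaining families the same holds with finitely many exceptions. For Hida families Howard obtained the last assertion under the assumption that one member has the expected analytic rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $M$ a positive integer prime to $p$. We regard $\Q^\alg$ as a subfield of $\C$ and of $\Q_r^\alg$ for every prime $r$, and write $v$ for the valuation of $\Q_p^\alg$ with $v(p)=1$. By a \emph{pair} $(g,\theta)$ we mean a Dirichlet character $\theta$ of conductor $p^t$, for some $t\ge2$, together with a newform
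$$
g=\sum_{n>0}a_n(g)q^n\in S_2(\Gamma_0(Np^t),\theta^2),\qquad N\mid M.
$$
The twist $f=g\otimes\theta^{-1}$ is a newform of level $Np^{2t}$ and trivial nebentype. We call the pair \emph{exceptional} if $\mathrm{ord}_{s=1}L(s,f)\ge2$. For any other pair, $f$ has analytic rank one if its root number is $-1$ and analytic rank zero if its root number is $+1$. One has $0\le v(a_p(g))\le1$, and we define the \emph{normalized slope} of the pair to be
$$
\lambda=\phi(p^{t-1})\cdot v(a_p(g)),
$$
where $\phi$ is Euler's function.

The pairs with $\lambda=0$ are weight two members of Hida families. Greenberg \cite{greenberg} conjectured that only finitely many of them are exceptional. Assuming that $p\nmid 6M\phi(M)$ and that the residual representation is absolutely irreducible, Howard \cite{howard} proved this for any Hida family in which one suitable member has analytic rank at most one. Families with complex multiplication are covered by Rohrlich \cite{rohrlich} and Jia \cite{jia}. Disegni \cite{disegni} proved generic nonvanishing of Heegner classes in certain special families, Pollack and Serban \cite{ps} gave criteria for the nonvanishing of critical values which can be checked in examples, and Vigni \cite{vigni} extended Howard's theorem to higher weight, subject to conjectures on algebraic cycles.

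The Hida families are only the first terms of an infinite sequence. By work of Liu--Wan--Xiao \cite{lwx} and Diao--Yao \cite{dy}, the pairs of any given normalized slope and large conductor lie on a bounded number of $p$-adic families, and the slopes of these families form a finite union of arithmetic progressions. There are thus $\asymp X$ families with $\lambda\le X$, each containing infinitely many pairs, and their slopes occupy $\asymp p^j$ classes modulo $\phi(p^j)$. We prove, with no further hypothesis, that each family contains only finitely many exceptional pairs. Our principal result is that almost every family contains none at all: \emph{the normalized slopes of the exceptional pairs, of all conductors taken together, occupy only $O((jp^j)^{2/3})$ classes modulo $\phi(p^j)$}. Consequently only $O((X\log X)^{2/3})$ of the families with $\lambda\le X$ have an exceptional member. Moreover there are whole arithmetic progressions of slopes, accounting for a proportion of all slopes as close to one as we please, on which the analytic rank is always as small as the functional equation allows. Both assertions appear below as Theorem \ref{main}.

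The proof takes place on the big Hecke algebra, which sees all the families at once. In \S\ref{sec:values} and \S\ref{sec:heegner} we show that the exceptional forms lie on a curve in this two-dimensional space. We treat the modular symbol $\{0,\infty\}$ as a class in local Galois cohomology, following Emerton--Pollack--Weston \cite{epw}, Zhou \cite{zhou} and Colmez--Wang \cite{cw}; our use of signs is akin to the local sign decomposition of \cite{bkno}. We then remove primes from the level one at a time, in the manner of Khare--Wintenberger \cite{kw} and Newton--Thorne \cite{nt}, and pass from central values to derivatives by means of logarithms of Heegner points, as in \cite{bdp,lzz}. It follows that exceptional forms have small Hecke fields. In \S\ref{sec:families} we show that a single family has only finitely many non-CM members with small Hecke field. For ordinary families a theorem of this kind is due to Hida \cite{hida}, and the use of sums of roots of unity in this context appears in Stubley \cite{stubley}. Finally, in \S\ref{sec:Q} we show that one exceptional member forces its family to pass $p$-adically close to the curve at the lower conductors. A determinant estimate in the style of Bombieri--Pila \cite{bp} shows that few classical points are that close. The periodicity in $\lambda$ comes from the operator $q\,d/dq$, as it does for the slopes themselves in \cite{bergdall,lwx}.

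One expects the set of all exceptional pairs to be finite, and we do not prove this. Our results leave room for an infinite sequence of exceptional pairs whose normalized slopes tend to infinity through a sparse set. We also prove nothing about central derivatives in weight greater than two.

From now on newforms denoted by $f$ have trivial nebentype, and $\Q(f)$ is the Hecke field of $f$. Implied constants may depend on $p$ and $M$.

\section{The boundary families}\label{sec:families}

\begin{Def}
A weight two newform $f$ is \emph{exceptional} if $\mathrm{ord}_{s=1}L(s,f)\ge2$.
\end{Def}

This property is preserved by $\mathrm{Gal}(\Q^\alg/\Q)$, by Shimura's algebraicity theorem and \cite[Corollary V.1.3]{gz}.

Let $\cS$ be a set of newforms $f$ of even weights $k$ and of levels $Np^n$ with $N\mid M$. Denote by $\T(\cS)$ the closed $\Z_p$-subalgebra of $\prod_{f\in\cS}\Z_p^\alg$ generated by the elements $T_\ell=(\ell^{1-k/2}a_\ell(f))_f$ for $\ell\nmid Mp$. It is a quotient of a finite product of pseudodeformation rings. Hence it is complete, semi-local and Noetherian, and is topologically generated by finitely many $T_\ell$. In particular there is a finite set of primes $\mathcal L$ such that the Hecke field of every such $f$ is generated by the $a_\ell(f)$ with $\ell\in\mathcal L$.

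The continuous characters $\theta$ of $\Z_p^\times$ form $p-1$ open discs with coordinate $z=\theta(u)$, where $u=1+p$. Let $\cC$ be the pullback along $\theta\mapsto\theta^2$ of the reduced cuspidal eigencurve of tame level $\Gamma_0(M)$, formed with $U_p$ and the $T_\ell$ for $\ell\nmid Mp$. Here a form of weight $k+2$ and nebentype $\psi$ has weight character $x^k\psi(x)$. The functions $\ba_\ell=\theta(\ell)^{-1}a_\ell$ on $\cC$ are bounded by $1$.

According to \cite{dy} there is a rational number $0<\epsilon\le1$ such that, over the annulus
$$
\cA=\{z:0<v(z-1)<\epsilon\},
$$
the curve $\cC$ is a disjoint union of pieces $\cC_\lambda$, finite and flat over $\cA$, on which $v(a_p)=\lambda\cdot v(z-1)$. The numbers $\lambda$, counted with multiplicity $\deg(\cC_\lambda/\cA)$, form a finite union of arithmetic progressions tending to infinity. In particular these degrees are bounded by a constant $D$. The families of the introduction are the geometrically irreducible components of the $\cC_\lambda$.

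Let $k\ge0$ be an integer, let $\zeta\ne1$ be in $\mu_{p^\infty}$, and let $Q\in\cC$ lie above $z=\zeta u^{k/2}$. We need two facts due to Coleman \cite{coleman}.
\begin{itemize}
\item[(C1)] If $Q$ has slope less than $k+1$, it is a classical cusp form of weight $k+2$. For even $k$ it therefore has a twist $f_Q$ of trivial nebentype, with $a_\ell(f_Q)=\ell^{k/2}\ba_\ell(Q)$.
\item[(C2)] If $Q$ has slope greater than $k+1$, it is obtained by applying $(q\,d/dq)^{k+1}$ to a point above $\zeta u^{-k/2-1}$. That point has the same values of the $\ba_\ell$, and its slope is smaller by $k+1$.
\end{itemize}
Apart from finitely many of small conductor, the pairs of normalized slope $\lambda$ are the classical cuspidal points of $\cC_\lambda$ above $\mu_{p^\infty}$.

A \emph{bounded function} will always be defined over a finite extension of $\Q_p$. After scaling, a nonzero bounded function $c$ on $\cA$ is a Laurent series in $z-1$ with integral coefficients and nonzero reduction. If the reduction has order $n$, then
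\begin{equation}\label{boundary}
v(c(z))=n\cdot v(z-1)\qquad\text{whenever $v(z-1)$ is small enough.}
\end{equation}
Taking norms, we see that a nonzero bounded function on a reduced, geometrically irreducible finite cover of $\cA$ has no zeros near the boundary $v(z-1)=0$.

The functions $z^a$ with $a\in\Z_p$ are linearly independent over $\Q_p^\alg$. Let $\mathcal G$ be their span over the ring of all algebraic integers, and let $\mathcal K$ be the fraction field of their span over $\Q_p^\alg$. Since $\mathcal G$ is a union of Laurent polynomial rings, it is integrally closed in $\mathcal K$.

\begin{Lem}\label{integral}
Let $\varphi$ be a bounded function on a reduced, geometrically irreducible finite cover $H$ of $\cA$. Suppose that for infinitely many $\zeta\in\mu_{p^\infty}$ there is a point $Q$ above $\zeta$ such that $\varphi(Q)$ is an algebraic integer of degree at most $d$ over $\Q(\zeta)$, with complex conjugates bounded independently of $\zeta$. Then the minimal polynomial of $\varphi$ over $\mathcal K$ has degree at most $d$ and coefficients in $\mathcal G$.
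\end{Lem}

\begin{proof}
An element of $\Z[\zeta]$ with bounded conjugates is a sum of boundedly many terms $\pm\zeta^a$. This case of Loxton's theorem \cite{loxton} follows from the fact that $\Z[\zeta]$ has a basis over $\Z[\mu_p]$ which consists of powers of $\zeta$ and is orthogonal for the Hermitian trace form. Passing to a subsequence, we may therefore assume that $\varphi(Q)$ is a root of
$$
X^{d}+\sum_{i=1}^m s_i\,\zeta^{a_i(\zeta)}X^{e_i},
$$
where $m$, the signs $s_i$ and the exponents $e_i<d$ are fixed, and $a_i(\zeta)$ converges to some $a_i\in\Z_p$. Put $\eta_i=\zeta^{a_i(\zeta)-a_i}$. The order of $\zeta$ divided by the order of $\eta=(\eta_i)$ tends to infinity, and the polynomial
$$
G(z,Y)=\mathrm{Norm}_{H/\cA}\Big(\varphi^d+\sum_i s_iY_iz^{a_i}\varphi^{e_i}\Big)
$$
satisfies $G(\zeta,\eta)=0$.

The coefficients of $G$ are bounded functions over some finite extension $L/\Q_p$. Choosing an echelon basis of their $L$-span, write $G=\sum_j c_j(z)h_j(Y)$, where $h_j\in L[Y]$ and the $c_j$ are integral with reductions of distinct orders $n_j$. Far enough along our sequence (\ref{boundary}) applies, and each $|n_i-n_j|\,v(\zeta-1)$ is smaller than the valuation of a uniformizer of $L(\eta)$. The nonzero terms $c_j(\zeta)h_j(\eta)$ then have distinct valuations, so every $h_j(\eta)$ is zero. For this $\eta$ the function $G(z,\eta)$ vanishes identically. As $H$ is irreducible, $\varphi$ is a root of a monic polynomial of degree $d$ over $\mathcal G$.
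\end{proof}

\begin{Prop}\label{hecke fields}
Fix $\lambda$ and $d$. There are only finitely many pairs $(g,\theta)$ of normalized slope $\lambda$ such that $f=g\otimes\theta^{-1}$ does not have complex multiplication and
$$
[\Q(f,\zeta):\Q(\zeta)]\le d,\qquad\text{where }\zeta=\theta(u).
$$
\end{Prop}

\begin{proof}
Suppose that infinitely many such pairs lie on one geometrically irreducible component $H$ of $\cC_\lambda$. By Lemma \ref{integral}, for each $\ell\nmid Mp$ the minimal polynomial of $\ba_\ell|_H$ over $\mathcal K$ has the form
$$
P_\ell(z,X)=\sum_{a,e}c_{a,e}\,z^aX^e,
$$
with algebraic integers $c_{a,e}$ and degree at most $d$ in $X$. Let $\Sigma_\ell\subset\Z_p$ be the finite set of exponents $a$ which occur. The main point is to bound $|\Sigma_\ell|$ independently of $\ell$.

Fix $n\ge0$ and $\kappa=\pm1$, and let $Q_i\in H$ lie above $u^n\zeta_i$, where the order of $\zeta_i$ tends to infinity. Suppose that $\sigma_i$ is an automorphism of the abstract field $\Q_p^\alg$ which fixes $\ba_\ell(Q_i)$, acts on $\mu_{p^\infty}$ by $\zeta\mapsto\zeta^\kappa$, and acts on the numbers $c_{a,e}u^{na}$ by a map $\sigma$ independent of $i$. Then
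\begin{equation}\label{transport}
\sigma(c_{a,e}u^{na})=c_{\kappa a,e}\,u^{n\kappa a}.
\end{equation}
Indeed, the bounded function $\sum\sigma(c_{a,e}u^{na})(z/u^n)^{\kappa a}\ba_\ell^e$ vanishes at every $Q_i$, hence on $H$, and the minimal polynomial is unique. We draw three consequences, using (C1) in each.

First take $n=1$ and $\sigma$ trivial on $\Q^\alg$. We find that $u^a$ is algebraic for every $a\in\Sigma_\ell$.

Next take $n=0,1$ and let $\sigma$ extend any complex conjugation of $\Q^\alg$. The numbers $\ba_\ell(Q_i)$ are totally real, so $\Sigma_\ell=-\Sigma_\ell$ and $\sigma(u^a)=u^{-a}$. Thus all complex conjugates of $u^a$ have absolute value $1$.

Lastly let $n=0$ or $1$ and put $F_\infty=\Q(\mu_{p^\infty})$. The equations $P_\ell(u^n\zeta_i,\ba_\ell(Q_i))=0$ for $\ell\in\mathcal L$ show that $[F_\infty(f_{Q_i}):F_\infty]$ is bounded by some $d'$. Let $F'$ be generated over $F_\infty$ by the numbers $c_{a,e}u^{na}$ belonging to any finite set of primes $\ell$. If $F'$ were contained in none of the fields $F_\infty(f_{Q_i})$, there would be automorphisms $\sigma_i$ fixing these fields and acting nontrivially on $F'$. A subsequence would contradict (\ref{transport}). Hence $[F':F_\infty]\le d'$. It follows that the numbers $u^a$, for all $\ell$ and all $a\in\Sigma_\ell$, lie in one finite extension of $F_\infty$. They also lie in $\Q_p$, which is linearly disjoint from $F_\infty$. They therefore lie in one number field $F$.

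Now fix $n\ge1$ and apply Lemma \ref{integral} to $\ell^n\ba_\ell$, regarding $H$ as a cover of $\cA$ by means of $z/u^n$. Its values above roots of unity of large order are Fourier coefficients of newforms of weight $2n+2$. Their conjugates are bounded by Deligne's theorem, and their degrees over $\Q(\zeta)$ are bounded because the $c_{a,e}u^{na}$ are algebraic. We conclude that $c_{a,e}(\ell^du^a)^n$ is an algebraic integer for every $n$. Hence $\ell^du^a$ is an algebraic integer, and so is $\ell^du^{-a}$. The number of possibilities for the divisor of $u^a$ in $F$ is thus bounded independently of $\ell$. By Kronecker's theorem the divisor determines $u^a$ up to a root of unity, and so determines $a$, since $u^a\in1+p\Z_p$. This proves that $|\Sigma_\ell|\le B$ for some constant $B$.

Choose $m>dB$ of our pairs so that no two of the forms $f_1,\dots,f_m$ are twists of one another. This is possible because a twisting character would be quadratic and unramified outside $Mp$. Let $\zeta_1,\dots,\zeta_m$ be the corresponding roots of unity. For every $\ell\nmid Mp$, the vector $(a_\ell(f_i))_i$ satisfies the $m$ monic equations $P_\ell(\zeta_i,X_i)=0$. These involve at most $dB$ unknown coefficients, and there are only finitely many possible tuples $(\zeta_i^a)_i$. All these vectors therefore lie in a fixed algebraic subset of affine $m$-space of dimension at most $dB$. By Chebotarev's theorem, so do the traces of all elements of $G_\Q$ on the Galois representations of $f_1,\dots,f_m$. But by Ribet's theorem \cite{ribet} and Goursat's lemma, the Zariski closure of the image of the product of these representations contains $\mathrm{SL}_2^m$. This is a contradiction.
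\end{proof}

\section{Results on central values}\label{sec:values}

In this section $r$ is an arbitrary prime, and $L/\Q_r$ is a large finite extension with integers $\co$, uniformizer $\varpi$ and residue field $\F$. Put $G=\PGL_2(\Q_r)$ and $U=\PGL_2(\Z_r)$, and let $U_t\subset U$ be the principal congruence subgroup of level $r^t$. For even $k\ge2$ put $S_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. The \emph{rank} of an admissible $L$-Banach representation $B$ of $U$ is the rank of its dual $B^*$ over $\co[[U_2]][1/r]$, divided by $[U:U_2]$.

The following estimate is of a type due to Harris \cite{harris}; see also \cite{ce,fu}.

\begin{Lem}\label{counting}
Let $B$ have rank $\rho$, and let $m(\tau)$ be the dimension of the space $\Hom_U(\tau,B\otimes_L\Q_r^\alg)$. Let $\tau$ run over either
\begin{enumerate}
\item the irreducible representations of $U/U_t$, with $X=r^t$; or
\item the representations $\sigma\otimes S_k$ with $k\le X$, where $X$ is an integer and $\sigma$ lies in a fixed finite set of irreducible smooth representations.
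\end{enumerate}
Then $\sum_\tau\dim\tau\cdot|m(\tau)-\rho\dim\tau|=O(X^2)$.
\end{Lem}

\begin{proof}
Suppose first that $\rho=0$, and choose $t_0\ge2$ so that $U_{t_0}$ acts trivially on each $\sigma$. Then $B$ embeds in a finite sum of spaces $\{\varphi\in C(U_{t_0},L):x*\varphi=0\}$, with $x\in\co[[U_{t_0}]]$ nonzero modulo $\varpi$. We must bound the kernel of $x$ on a finite-dimensional space $P$ of functions. In case (a) this consists of the functions on $U_{t_0}/U_t$, and in case (b) it is spanned by the matrix coefficients of the $S_k$ with $k\le X$.

In either case every $\co$-valued function in $P$ is invariant modulo $\varpi$ under some fixed $U_t$ with $r^t=O(X)$. To see this in case (b), use the coordinates $\left(\begin{smallmatrix}1&b\\c&d\end{smallmatrix}\right)$. Multiplication by $\det^X$, which is $1$ modulo $r$, turns the function into an $\co$-valued polynomial of degree at most $2X$, and the binomial coefficients $\binom{\cdot}{n}$ with $n<r^s$ have period $r^s$ modulo $r$. The kernel in question therefore has dimension at most that of the cokernel of $x$ on $\F[U_{t_0}/U_t]$. The graded ring of this group algebra is $\F[x_1,x_2,x_3]/(x_i^{r^{t-t_0}})$, and the symbol of $x$ is a fixed nonzero polynomial. Hence the dimension is $O(r^{2t})$.

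In general, the Noetherian ring $\co[[U]]$ is prime, because $U$ has no nontrivial finite normal subgroup \cite{ab}. Its ring of fractions is therefore simple. So for suitable integers with $b/a=\rho$ there are $U$-maps $B^a\to C(U,L)^b$ and $C(U,L)^b\to B^a$ whose kernels have rank zero. As $\tau$ occurs $\dim\tau$ times in $C(U,L)\otimes\Q_r^\alg$, the lemma follows from the first case.
\end{proof}

Fix an integer $N$ prime to $r$ and signs $\varepsilon=(\varepsilon_\ell)_{\ell\mid N}$. Let $\cN(N,\varepsilon)$ be the set of newforms, of any even weight and any level $Nr^n$, whose Atkin--Lehner eigenvalue at each $\ell\mid N$ is $\varepsilon_\ell$. Consider the compactly supported completed $H^1$ of modular curves of tame level $\Gamma_0(N)$, with coefficients in $L$. Let $V$ be the closed subspace on which the centre acts trivially, the trace maps to smaller tame levels vanish, and the Atkin--Lehner involutions act by $\varepsilon$. This is an admissible unitary representation of $G$, and complex conjugation splits it as $V^+\oplus V^-$. By \cite{emerton}, over $\Q_r^\alg$ the locally algebraic vectors of each of $V^\pm$ are the sum of an Eisenstein part and
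\begin{equation}\label{lalg}
\bigoplus_{f\in\cN(N,\varepsilon)}\pi_r(f)\otimes S_k,
\end{equation}
where $k$ is the weight of $f$ and $\pi_r(f)$ is its local component at $r$.

Let $\bM$ be the $\co$-dual of the unit ball of $V$. Put $\gamma=\diag(r,1)$ and $T_0=\diag(\Z_r^\times,1)$. For a Banach representation $\Pi$ of $G$, let $E(\Pi)$ be the space of $T_0$-coinvariants of $(\Pi^*)^{\gamma=1}$. It pairs with $\Pi^{T_0}$, and the Weyl element acts on it as an involution. We use the following facts from the $p$-adic Langlands correspondence, all valid for every prime $r$.
\begin{itemize}
\item[(L1)] Colmez's exact functor $W$ takes subquotients of $\bM$ to compact $G_{\Q_r}$-modules. On an object of finite length its value is finite, and is zero only when the object is finite, in which case it does vanish. For each subquotient $\bM'$ there is a natural map
$$
(\bM')^{\gamma=1}\to H^1_{\mathrm{Iw}}(\Q_r,W(\bM'))\to H^1(\Q_r,W(\bM')).
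$$
If $\Pi$ is absolutely irreducible and non-ordinary, then $W(\Pi^*)$ is absolutely irreducible of dimension two, and this map identifies $E(\Pi)$ with the two-dimensional space $H^1(\Q_r,W(\Pi^*))$. See \cite{colmez,cd,cdp}.
\item[(L2)] A finite product $R$ of pseudodeformation rings of $G_{\Q_r}$ acts on $\bM$, commuting with all $G$-endomorphisms. Both $\mathrm{End}_G(\bM)$ and $W(\bM)$ are finitely generated over $R$. A closed subrepresentation of $V$ on which $R$ acts through an absolutely irreducible pseudocharacter is, after a finite extension of scalars, a finite direct sum of copies of one absolutely irreducible non-ordinary $\Pi$. See \cite{pt}.
\item[(L3)] On the Hecke eigenspace of a newform $f$, the ring $R$ acts through the restriction to $G_{\Q_r}$ of the suitably normalized Galois pseudocharacter of $f$. See \cite[\S6.3]{pan} and \cite[\S7]{pt}.
\end{itemize}

Let $A\subset\mathrm{End}_G(\bM)$ be the commutative Noetherian ring generated by $R$ and the $T_\ell$ with $\ell\nmid Nr$. Each $f\in\cN(N,\varepsilon)$ gives a homomorphism $b\mapsto b(f)$ on $A$, and we say that $f$ \emph{lies on} an ideal $I$ if this homomorphism kills $I$. Let $\rho(I)$ be the rank of $V[I]$.

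Given ideals $I\subset I'$, let $n(\tau)$ be the multiplicity of $\tau$ in the part of (\ref{lalg}) coming from forms which lie on $I$ but not on $I'$. In both cases of Lemma \ref{counting} the Eisenstein vectors contribute $O(X^2)$, as one sees by counting cusps. Hence
\begin{equation}\label{density}
\sum_\tau\dim\tau\cdot\big|2n(\tau)-(\rho(I)-\rho(I'))\dim\tau\big|=O(X^2).
\end{equation}

\begin{Def}
A prime $\fp\subset A$ is \emph{thick} if $\rho(\fp)>\rho(\fp+bA)$ for every $b\notin\fp$. It is \emph{good} if there is a $b\notin\fp$ such that $L(k/2,f)\neq0$ for every $f$ of root number $+1$ which lies on $\fp$ and has $b(f)\ne0$.
\end{Def}

\begin{Lem}\label{supply}
Let $\fp$ be thick, let $b\notin\fp$, and let $w=\pm1$. The forms of root number $w$ which lie on $\fp$ and have $b(f)\ne0$ include
\begin{enumerate}
\item $\gg X^2$ forms of level $N$ and weight at most $X$, for all large $X$;
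\item if $r$ is odd, a form of weight two and level divisible by $r^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
A form of level $N$ has root number $(-1)^{k/2}\prod\varepsilon_\ell$. Thus (a) follows from (\ref{density}) with $\tau=S_k$.

For (b) take $\tau$ to be induced from a primitive character $\theta$ of the diagonal torus modulo $r^t$, where $t\ge2$. It is irreducible of dimension $(r+1)r^{t-1}$. It occurs in $\pi_r(f)$ only if $\pi_r(f)$ is a principal series whose characters restrict to $\theta^{\pm1}$ on $\Z_r^\times$, and the local root number is then $\theta(-1)$. For either value of $\theta(-1)$ these representations have $\sum(\dim\tau)^2\gg r^{3t}$. By (\ref{density}) one of them has $n(\tau)>0$ when $t$ is large.
\end{proof}

\begin{Prop}\label{dichotomy}
If a thick prime $\fp$ is not good, then there is a $b\notin\fp$ such that $L(k/2,f)=0$ for every $f$ lying on $\fp$ with $b(f)\neq0$.
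\end{Prop}

\begin{proof}
Let $\cX^\pm$ be the set of primitive Dirichlet characters with $\chi^2=1$, $\chi(-1)=\pm1$, and $\chi(\ell)=1$ for all $\ell\mid Nr$. If $\chi$ has conductor $m$, let $n_m$ be the adelic matrix equal to $\left(\begin{smallmatrix}1&1/m\\0&1\end{smallmatrix}\right)$ at the primes dividing $m$ and to $1$ elsewhere. The twisted modular symbol
$$
\mu_\chi(\varphi)=\int_{\mathbb R_{>0}\times\prod_{\ell\ne r}\Z_\ell^\times}\chi(y)\,\varphi(\diag(y,1)n_m)
$$
is a fixed finite combination of integrals along paths between cusps, so it defines an element of $V^*$. As in the proof of the functional equation, use left invariance under the rational matrices $\diag(r,1)$, $\diag(-1,1)$ and the Weyl element. One finds that $\mu_\chi$ is fixed by $\gamma$, and that on its class in $E(V)$
\begin{equation}\label{signs}
\begin{array}{l}
\text{complex conjugation acts by }\chi(-1),\\
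\text{the Weyl element acts by }-\chi(-1)\prod\varepsilon_\ell.
\end{array}
\end{equation}
On the $T_0$-invariant locally algebraic vectors belonging to $f$, the functional $\mu_\chi$ is the Hecke integral for $f\otimes\chi$ at the central point. It is therefore nonzero on these vectors if and only if $L(k/2,f\otimes\chi)\ne0$. By Friedberg--Hoffstein \cite{fh}, if $f$ has root number $\pm1$ then this happens for some $\chi\in\cX^\pm$.

Put $\mathbf W=W(\bM/\fp\bM)[1/r]$. Let $c_\chi\in H^1(\Q_r,\mathbf W)$ be the image of $\mu_\chi$ under (L1). Let $Z^\pm$ be the submodule generated by the $c_\chi$ with $\chi\in\cX^\pm$, and let $d^\pm$ be its rank over $A/\fp$. Choose $b\notin\fp$ such that $\mathbf W$, its Galois cohomology groups, and the quotients $H^1/Z^\pm$ all become free on inverting $b$. We also arrange that the pseudocharacter of (L2) is absolutely irreducible wherever $b$ is nonzero. This is an open condition. By (L3) it holds at non-ordinary forms of level $N$, and such forms lie on $\fp$ by Lemma \ref{supply}(a), since the number of ordinary forms in each weight is bounded.

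Let $f$ lie on $\fp$ with $b(f)\ne0$, and extend scalars as necessary. By (L2) and (\ref{lalg}), both halves $V[f]^\pm$ of the eigenspace of $f$ are isomorphic to one and the same absolutely irreducible $\Pi$. By our choice of $b$, the fibre of $H^1(\Q_r,\mathbf W)$ at $f$ is
$$
E(V[f]^+)\oplus E(V[f]^-)\cong E(\Pi)\oplus E(\Pi),
$$
and the image of $Z^\pm$ in it has dimension $d^\pm$. By (\ref{signs}) these two images lie in the two summands respectively, and in opposite eigenspaces of the Weyl element. Since $\dim E(\Pi)=2$, we get $d^++d^-\le2$. On the other hand Lemma \ref{supply} provides such an $f$ of either root number, so $d^\pm\ge1$. Therefore $d^+=1$.

Suppose that the class $c_1$ of the trivial character is not torsion. Replacing $b$ by a multiple, we may assume that $c_1$ generates $Z^+[1/b]$. If $f$ as above has root number $+1$, some $\mu_\chi$ with $\chi\in\cX^+$ is nonzero on a $T_0$-invariant locally algebraic vector of $V[f]$. Then so is $\mu_1$, whence $L(k/2,f)\ne0$. This would make $\fp$ good. Hence $c_1$ is torsion. It then vanishes in the fibre at every $f$ as above, and so $L(k/2,f)=0$.
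\end{proof}

\begin{Prop}\label{good}
For all $r$, $N$ and $\varepsilon$, every thick prime is good.
\end{Prop}

\begin{proof}
Call a set of newforms of fixed level \emph{negligible} if it has $o(X^2)$ members of weight at most $X$. Let $\mathrm P(N)$ be the assertion that the newforms of level $N$ with root number $+1$ and vanishing central value form a negligible set. This assertion does not involve $r$. Let $\mathrm G(N,r)$ be the assertion of the proposition for given $N$ and $r$, and all $\varepsilon$.

By Lemma \ref{supply}(a) and Proposition \ref{dichotomy}, $\mathrm P(N)$ implies $\mathrm G(N,r)$ for every $r\nmid N$.

We claim that $\mathrm G(N,r)$ implies $\mathrm P(Nr^n)$ for every $n\ge0$. If not, then for some $\varepsilon$ the set $\mathcal B$ of forms in $\cN(N,\varepsilon)$ of level $Nr^n$, root number $+1$ and vanishing central value is not negligible. Choose an ideal $\fp$ maximal among those on which a non-negligible subset of $\mathcal B$ lies. It is prime, and for every $b\notin\fp$ the members of $\mathcal B$ on $\fp$ with $b(f)\ne0$ form a non-negligible set. So $\fp$ is not good. Applying (\ref{density}) with $\sigma$ running over the irreducible representations of $U/U_n$ shows that $\fp$ is thick. This proves the claim.

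By induction on the number of prime factors of $N$, it remains to prove $\mathrm G(1,2)$. Let $U'\subset\PGL_2(\Z_2)$ be the image of the group of matrices which are $1$ modulo $2$ and have determinant $1$ modulo $4$. It is a pro-$2$ subgroup of index $12$. It is torsion free, because a matrix of trace zero which is $1$ modulo $2$ has determinant $-1$ modulo $4$. Thus $\co[[U']]$ is a domain \cite{ab}, and all ranks lie in $\frac1{12}\Z$.

There are $k/12+O(1)$ eigenforms of level one and weight $k$. Lemma \ref{counting} and (\ref{lalg}) show that $V^\pm$ has rank $1/12$, and that $V^+[I]$ and $V^-[I]$ have equal rank for every $I$. Hence $\rho$ takes only the values $0$ and $1/6$. If $\fp$ is thick and $b\notin\fp$, it follows from (\ref{density}) that all but $O(X)$ of the level one eigenforms of weight at most $X$ lie on $\fp$ and have $b(f)\ne0$. A positive proportion of level one eigenforms have nonzero central value \cite{luo}, so $\fp$ is good by Proposition \ref{dichotomy}.
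\end{proof}

One could also start the induction from the recent theorem of Jin \cite{jin}, that every level one eigenform of root number $+1$ has nonzero central value.

\begin{Lem}\label{dimension}
Take $r=p$ and $N\mid M$. Let $\cS\subset\cN(N,\varepsilon)$, and let $I\subset A$ be the ideal of elements vanishing on $\cS$. Then $\dim\T(\cS)\le3$. If $\rho(I)=0$ then $\dim\T(\cS)\le2$.
\end{Lem}

\begin{proof}
For a subquotient $\bM'$ of $\bM$ which is stable under $A$ and $G$ and killed by $\varpi$, let $\delta(\bM')\le3$ be its Gelfand--Kirillov dimension over $\F[[U_2]]$. We claim that $\delta(\bM')\ge s+1$ whenever $W(\bM')$ is nonzero with support of dimension at least $s$ in $\mathrm{Spec}\,A$.

For $s=0$ this says that $\bM'$ is infinite. For $s>0$, choose $b$ in the radical of $A$ which does not vanish identically on some component of the support of dimension at least $s$. Replacing $\bM'$ by $b^n\bM'$ for large $n$, we may assume that $b$ is injective on $\bM'$. Then $\delta(\bM'/b\bM')<\delta(\bM')$ by additivity of multiplicities. As the support of $W(\bM'/b\bM')=W(\bM')/bW(\bM')$ has dimension at least $s-1$, the claim follows by induction.

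Let $\bM_I$ be the dual of the unit ball of $V[I]$. The support of $W(\bM_I)$ contains every $f\in\cS$, so it is all of $\mathrm{Spec}\,A/I$. The claim gives $\dim A/I\le\delta(\bM_I/\varpi)$. If $\rho(I)=0$ then $\bM_I/\varpi$ is a torsion $\F[[U_2]]$-module, since $\bM_I$ has no $\varpi$-torsion, and so $\delta(\bM_I/\varpi)\le2$. Finally, by (L3) the ring $A/I$ is generated by $\T(\cS)$ and $\co$, so it has the same dimension as $\T(\cS)$.
\end{proof}

\section{Results over quadratic imaginary fields}\label{sec:heegner}

We now take $r=p$ and $N\mid M$. Let $\cS$ be the set of forms in $\cN(N,\varepsilon)$ of weight two and level divisible by $p^2$. These have $a_p(f)=0$, and for $\ell\mid N$ the coefficient $a_\ell(f)$ is determined by $N$ and $\varepsilon$. Thus $T_n=(a_n(f))_f$ lies in $\T(\cS)$ for every $n$. Let $K$ be a quadratic imaginary field in which every prime dividing $2Np$ splits, and let $\epsilon_K$ be its character. For $f\in\cS$ the product $L(s,f/K)=L(s,f)L(s,f\otimes\epsilon_K)$ has odd order at $s=1$.

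\begin{Prop}\label{heegner}
There are a finite unramified extension $\co'$ of $\Z_p$ and an element $\beta\in\T(\cS)\otimes_{\Z_p}\co'$ such that, for all $f\in\cS$,
$$
\beta(f)=0\iff L'(1,f/K)=0.
$$
\end{Prop}

\begin{proof}
Let $\mathcal U$ be the ordinary locus of $X_0(N)$ over $\Z_p$. For $f\in\cS$ the series
$$
F_f=\sum_{p\nmid n}n^{-1}a_n(f)q^n=\lim_{m\to\infty}(q\,d/dq)^{(p-1)p^m-1}f
$$
is a $p$-adic modular form of weight zero, that is, a function on $\mathcal U$. Fix an ideal $\mathfrak N\subset\co_K$ with $\co_K/\mathfrak N\cong\Z/N\Z$, and let $x_1,\dots,x_h$ be the corresponding Heegner points of conductor one on $X_0(N)$. Since $p$ splits in $K$, they lie in $\mathcal U(\co')$ for a finite unramified $\co'$. Put $\beta(f)=\sum_iF_f(x_i)$.

Let $\cS'\subset\cS$ be finite and stable under $G_{\Q_p}$, and let $\alpha:\T(\cS')\to\Z_p$ be linear. Then $\sum n^{-1}\alpha(T_n)q^n$ is a linear combination of the $F_f$ whose $q$-expansion has coefficients in $\Z_p$. By the $q$-expansion principle its values at the $x_i$ lie in $\co'$. By duality $\beta$ comes from $\T(\cS')\otimes\co'$, and in the limit it comes from $\T(\cS)\otimes\co'$.

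Suppose that $f$ has level $Np^n$, and let $\omega_f$ be its differential. The canonical subgroup defines a section $s:\mathcal U\to X_0(Np^n)$. We claim that
\begin{equation}\label{log}
F_f(x)=\log_{\omega_f}(s(x)-\infty)
\end{equation}
for points $x$ of good ordinary reduction. The section lands in the smooth locus of the Katz--Mazur model, which maps to the N\'eron model of the Jacobian. The right side of (\ref{log}) is therefore analytic on each residue disc. Both sides have differential $s^*\omega_f$, so their difference is constant on each disc. Since $U_pf=0$, both sides sum to zero over the $p$ points of the divisor $U_px$. These points lie in a single residue disc, the preimage under Frobenius of the disc of $x$. So the difference vanishes on that disc, and as $x$ varies we obtain (\ref{log}).

The $s(x_i)$ are Heegner points of conductor one on $X_0(Np^n)$. Hence $\beta(f)=\log_{\omega_f}(y)$, where $y=\sum_i(s(x_i)-\infty)$. By Gross--Zagier \cite{gz}, the $f$-component of $y$ vanishes if and only if $L'(1,f/K)=0$. In that case $\beta(f)=0$.

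Otherwise the image $y_f$ of $y$ in the abelian variety $A_f$ has infinite order. It agrees with its complex conjugate up to sign and torsion, and $A_f$ is simple over $\Q$, so $\Z y_f$ is Zariski dense in $A_f$. If $\log_{\omega_f}(y_f)$ were zero, the $p$-adic analytic subgroup theorem \cite{matev} would place $y_f$ in an algebraic subgroup on which $\omega_f$ vanishes. Hence $\beta(f)\ne0$. (This last step is a case of a theorem of Burungale--Skinner--Wan \cite{bsw}.)
\end{proof}

\begin{Cor}\label{curve}
Let $\mathcal E$ be the set of exceptional newforms of level $Np^n$, for all $N\mid M$ and all $n\ge2$.
\begin{enumerate}
\item The ring $\T(\mathcal E)$ has dimension at most $2$.
\item There are $O(p^t)$ exceptional pairs $(g,\theta)$ with $\theta$ of conductor $p^t$.
\item There is a $d$ such that $[\Q(f,\zeta):\Q(\zeta)]\le d$ for every exceptional pair, where $f=g\otimes\theta^{-1}$ and $\zeta=\theta(u)$.
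\end{enumerate}
\end{Cor}

\begin{proof}
There are finitely many choices of $(N,\varepsilon)$. Fix one, and let $I\subset A$ be the ideal of elements vanishing on $\mathcal E\cap\cS$. We claim that $\rho(I)=0$. If not, choose $\fp\supset I$ maximal subject to $\rho(\fp)>0$. If $ab\in\fp$ then $\rho(\fp)\le\rho(\fp+aA)+\rho(\fp+bA)$, so $\fp$ is prime, and it is thick. By Proposition \ref{good} and Lemma \ref{supply}(b), some $f_0\in\cS$ with $L(1,f_0)\ne0$ lies on $\fp$. By Bump--Friedberg--Hoffstein \cite{bfh} we may choose $K$ so that $L'(1,f_0/K)\neq0$.

The element $\beta$ of Proposition \ref{heegner} vanishes on $\mathcal E\cap\cS$. As this set is stable under $G_{\Q_p}$, so do the coordinates of $\beta$ with respect to a $\Z_p$-basis of $\co'$. These coordinates lift to elements of $I$, and therefore vanish at $f_0$. This contradicts $\beta(f_0)\ne0$ and proves the claim.

Part (a) now follows from Lemma \ref{dimension}. By Lemma \ref{counting} the space of $U_t$-invariants in $V[I]$ has dimension $O(p^{2t})$. A pair of conductor $p^t$ has $\dim\pi_p(f)^{U_t}\ge p^t$, and $f$ arises from only two pairs. This gives (b). Since Galois conjugates of exceptional pairs are exceptional, $[\Q(f):\Q]=O(p^t)$. An automorphism fixing $f$ sends $\theta$ to $\theta^{\pm1}$, so $\Q(f)$ contains $\zeta+\zeta^{-1}$. This gives (c).
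\end{proof}

\section{Results over $\Q$}\label{sec:Q}

Let $\cS$ now be the set of all weight two newforms of level $Np^n$ with $N\mid M$ and $n\ge2$, and put $\T=\T(\cS)$. By Lemma \ref{dimension} the ring $\T/p\T$ has dimension at most $2$. By Corollary \ref{curve}(a) the ring $\T(\mathcal E)/p\T(\mathcal E)$ has dimension at most $1$. Using prime avoidance, choose $b$ in the radical of $\T$ such that $b$ vanishes on $\mathcal E$ and $\dim\T/(p,b)\le1$. Then choose $x$ in the radical such that $\T/(p,b,x)$ is finite. Thus $\T$ is generated as a $\Z_p[[x,b]]$-module by finitely many elements $e_1,\dots,e_m$.

\begin{Prop}\label{near}
Fix $\delta>0$ and let $j$ be large. There are $O_\delta((jp^j)^{2/3})$ values $\lambda<\phi(p^j)$ for which $\cC_\lambda$ has a point $Q$, lying above a root of unity of order $p^j$, with $v(b(f_Q))\ge\delta$.
\end{Prop}

\begin{proof}
The points in question have slope less than $1$, so $f_Q$ is defined. Let $\mathcal Q$ be the set of all the resulting forms $f_Q$. The $G_{\Q_p}$-orbit of each $Q$ has at least $\phi(p^j)$ elements, and each form comes from at most two points. It therefore suffices to show that $Y=|\mathcal Q|/p^j$ is $O_\delta((jp^j)^{2/3})$.

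Let $\cS_j\supset\mathcal Q$ be the set of forms in $\cS$ of level dividing $Mp^{2j+2}$. It is stable under $G_\Q$ and has $O(p^{2j})$ elements. The series $\sum_{(n,Mp)=1}a_n(f)q^n$, for $f\in\cS_j$, are linearly independent cusp forms of level $M^3p^{2j+2}$. By the valence formula there are integers $n_i=O(p^{2j})$ prime to $Mp$, for $1\le i\le|\cS_j|$, such that
$$
\Delta=\det\big(a_{n_i}(f)\big)_{i,\,f\in\cS_j}\ne0.
$$
Now $\Delta^2$ is a rational integer, and $|a_n(f)|=O(n)$. Hadamard's inequality gives
\begin{equation}\label{upper}
v(\Delta)=O(jp^{2j}).
\end{equation}

The residue field of $Q$ has degree at most $Dp^j$ over $\Q_p$, so $v(x(f))\ge1/(Dp^j)$ for $f\in\mathcal Q$. On $\mathcal Q$ the monomial $e_hx^ib^l$ thus has valuation at least
$$
\frac{i}{Dp^j}+l\delta.
$$
The number of triples $(h,i,l)$ for which this quantity is at most $y$ is $O_\delta(p^j(y+1)^2)$. So among any $|\mathcal Q|$ distinct triples, at least half have this quantity $\ge c\sqrt Y-1$, where $c>0$ is independent of $j$.

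Expand each $T_{n_i}$ as a convergent $\Z_p$-linear combination of the monomials. By multilinearity, every maximal minor formed from the columns indexed by $\mathcal Q$ has valuation at least $\frac12|\mathcal Q|(c\sqrt Y-1)$. Laplace expansion along these columns gives the same lower bound for $v(\Delta)$. Comparing with (\ref{upper}), we find $Y(c\sqrt Y-1)=O(jp^j)$, as required.
\end{proof}

We can now prove the theorem announced in the introduction.

\begin{Thm}\label{main}
Let $p$ be an odd prime and $M$ a positive integer prime to $p$.
\begin{enumerate}
\item For every $X$, only finitely many exceptional pairs have normalized slope at most $X$.
\item For every $j\ge1$, the normalized slopes of all the exceptional pairs represent $O((jp^j)^{2/3})$ classes in $\Q/\phi(p^j)\Z$.
\end{enumerate}
In particular, for all but $O((X\log X)^{2/3})$ values $\lambda\le X$, every pair $(g,\theta)$ of normalized slope $\lambda$ satisfies
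$$
\mathrm{ord}_{s=1}L(s,g\otimes\theta^{-1})=\begin{cases}1&\text{if the root number is }-1,\\0&\text{if the root number is }+1.\end{cases}
$$
\end{Thm}

\begin{proof}
Only finitely many normalized slopes are at most $X$. By Corollary \ref{curve}(c) and Proposition \ref{hecke fields}, each belongs to only finitely many exceptional pairs without complex multiplication. The forms in $\cS$ with complex multiplication come from finitely many quadratic imaginary fields. For each field, their Hecke characters are twists of a single conjugation-equivariant character of type $(1,0)$ by finite order anticyclotomic characters unramified outside $Mp$. All but finitely many such twists have analytic rank at most one, by Jia's extension \cite{jia} of Rohrlich's theorem. This proves (a).

For (b), we first show that $b$ defines a function on each $\cC_\lambda$. Write $b$ as a limit of polynomials $b_n$ in the $T_\ell$ with coefficients in $\Z$, and substitute $\ba_\ell$ for $T_\ell$. The coefficients of the characteristic polynomial of $b_n-b_{n'}$ over $\cA$ are functions defined over $\Q_p$ and bounded by $1$. Such functions form a compact set for uniform convergence on closed subannuli. As $n,n'\to\infty$, the non-leading coefficients tend to zero at every root of unity of large order, by (C1). By (\ref{boundary}) their only limit point is zero. So the $b_n$ converge to a function $\mathbf b$ on $\cC_\lambda$, bounded by $1$. Its value at a point depends only on the values of the $\ba_\ell$ there, and at a pair $Q$ it is $b(f_Q)$. Put
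$$
\bN_\lambda=\mathrm{Norm}_{\cC_\lambda/\cA}(\mathbf b).
$$

We may assume that $j$ is large, so that $1/\phi(p^j)\le\epsilon/2$. Consider the exceptional pairs for which $\theta(u)$ has order $p^s$. By Corollary \ref{curve}(b) they form a bounded number of $G_{\Q_p}$-orbits, and the slope is constant on each orbit. Those with $s\le j$ thus account for $O(j)$ slopes.

Suppose then that $\cC_\lambda$ contains an exceptional pair with $s>j$. The function $\bN_\lambda$ vanishes at all $\phi(p^s)$ roots of unity of order $p^s$. For $0<y<\epsilon$ let $\nu(y)$ be the minimum of $v(\bN_\lambda(z))$ on the circle $v(z-1)=y$. Unless $\bN_\lambda=0$, the function $\nu$ is nonnegative, concave and piecewise linear, and its slope drops by at least $\phi(p^s)$ at $y=1/\phi(p^s)$. It therefore dominates the tent function which vanishes at $0$ and $\epsilon$ and has exactly this drop. That is, $\nu(y)\ge1-y/\epsilon$ for $y\ge1/\phi(p^s)$. In either case
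\begin{equation}\label{descent}
v(\bN_\lambda(z))\ge\tfrac12\qquad\text{whenever }v(z-1)=1/\phi(p^j).
\end{equation}
This bound does not depend on $s$.

Write $\lambda=\lambda_0+(k+1)\phi(p^j)$ with $0\le\lambda_0<\phi(p^j)$ and $k\ge-1$ an integer. Discarding one class, we may assume that $\lambda_0>0$. Let $\zeta$ have order $p^j$. We claim that
\begin{equation}\label{reduced}
v(\bN_{\lambda_0}(\zeta))\ge\frac1{2D}.
\end{equation}
If $k=-1$ this follows from (\ref{descent}). If $k\ge0$, then (\ref{descent}) gives a point of $\cC_\lambda$ above $\zeta u^{k/2}$ at which $v(\mathbf b)\ge1/(2D)$. Its slope exceeds $k+1$. By (C2) there is a point of $\cC_{\lambda_0}$ above $z'=\zeta u^{-k/2-1}$ at which $\mathbf b$ takes the same value, and so $v(\bN_{\lambda_0}(z'))\ge1/(2D)$. As $\bN_{\lambda_0}$ is bounded by $1$ on the open disc of radius $|\zeta-1|$ about $\zeta$,
$$
v\big(\bN_{\lambda_0}(z')-\bN_{\lambda_0}(\zeta)\big)\ge v(z'-\zeta)-v(\zeta-1)\ge\tfrac12.
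$$
This proves (\ref{reduced}).

By (\ref{reduced}), some point $Q\in\cC_{\lambda_0}$ above $\zeta$ has $v(b(f_Q))\ge1/(2D^2)$. Proposition \ref{near} leaves $O((jp^j)^{2/3})$ possibilities for $\lambda_0$, which proves (b). For the last assertion take the least $j$ with $\phi(p^j)>X$.
\end{proof}

By Gross--Zagier \cite{gz} and Kolyvagin--Logachev \cite{kl}, for every pair which is not exceptional the abelian variety $A_f$ has finite Shafarevich--Tate group, and its Mordell--Weil rank is $\dim A_f$ or $0$ according as the root number is $-1$ or $+1$. Theorem \ref{main} thus determines the rank for every pair in almost every family. The case $\lambda=0$ of part (a) shows that the equivalent conditions in the main theorem of \cite{howard} are always satisfied, so that the big Selmer group considered there has rank one whenever the generic root number is $-1$.

\end{document}
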